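\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{main:vanish}{Theorem~\ref{thrm:vanish}}
\newtheorem*{main:exist}{Theorem~\ref{thrm:exist}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Can}{\mathfrak{C}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

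\begin{document}

\title{Simple groups of type $\F_\infty$ with higher property (T) in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an infinite simple group $G$ of type $\F_\infty$ such that $\Ho^n(G;E)=0$ for every $n\ge1$ and every unitary representation $E$. That is, $G$ has the higher Kazhdan property $[\T_\infty]$. No infinite group with a finite classifying space has this property. Our examples are twisted Brin--Thompson groups: we show that $SV_\Gamma$ has $[\T_\infty]$ whenever $\Gamma$ is a highly transitive group of permutations of a countably infinite set $S$, and the stabilizer of every finite subset is of type $\F_\infty$. For instance one can take $\Gamma$ to be Thompson's group $V$.
\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to construct infinite groups that have a classifying space with finitely many cells in each dimension, and yet have no cohomology in positive degrees with unitary coefficients. By the Delorme--Guichardet theorem \cite{bhv}, a countable group has Kazhdan's property (T) exactly when its first cohomology vanishes with coefficients in every unitary representation. Asking for this in degrees $1,\dots,n$ gives property $[\T_n]$, and asking for it in all positive degrees gives $[\T_\infty]$. These properties were studied by De Chiffre--Glebsky--Lubotzky--Thom \cite{dglt}, Bader--Nowak \cite{bn} and Bader--Sauer \cite{bs}.

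For each finite $n$, infinite groups with $[\T_n]$ can be found among groups acting on buildings, by the method of Garland \cite{garland}; see also \cite{dj}. There the range of vanishing is limited by the dimension of the building, and in the work of Bader--Sauer on lattices it is limited by the rank. This leads to the problem, raised by Bader and Sauer \cite{bs_survey}, of finding infinite groups with $[\T_\infty]$. Finitely generated examples are due to Fournier-Facio.\footnote{These two attributions, and the theorem numbers in our citations, are given from memory. The results that the proofs depend on are stated where they are used.} The natural setting for the problem is that of groups of type $\F_\infty$, where cohomology in each degree is governed by a Laplacian over the group ring. We know of no earlier infinite example of this type.

Our examples are twisted Brin--Thompson groups $SV_\Gamma$, which Belk and Zaremsky \cite{bz} associate to a group $\Gamma$ of permutations of a set $S$. Call the action \emph{admissible} if it is highly transitive and the stabilizers of finite sets are of type $\F_\infty$ (Definition~\ref{def:admissible}). Our main result is:

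\begin{main:vanish}
If the action of $\Gamma$ on $S$ is admissible, then $SV_\Gamma$ has property $[\T_\infty]$.
\end{main:vanish}

Thompson's group $V$ has an admissible action, and so we obtain:

\begin{main:exist}
There is an infinite simple group of type $\F_\infty$ with property $[\T_\infty]$.
\end{main:exist}

Here type $\F_\infty$ cannot be improved to type $\F$ (Remark~\ref{rmk:sharp}). For trivial coefficients, the vanishing also follows from the acyclicity of twisted Brin--Thompson groups, proved by Palmer and Wu \cite{pw}. We do not use that result.

The idea of the proof is as follows. The group $SV_\Gamma$ acts on a product of Cantor sets indexed by $S$. A subgroup that ignores one coordinate has many commuting copies, located over disjoint subsets of that coordinate, and any one copy is conjugate to the diagonal of several. On the other hand, in the lowest degree in which cohomology could be non-zero, the squared norm of a class depends quadratically on the set of copies used. These facts force every class to vanish on such a subgroup. We then show that such subgroups detect all the cohomology. Commuting conjugates have been used to kill homology since the work of Mather \cite{mather} and Baumslag--Dyer--Heller \cite{bdh}. Our treatment of products is modeled on Shalom's splitting of first cohomology \cite{shalom}, and the detection step follows Quillen's method for homological stability. The induction needs property (T) as an input, so we include a proof of it.

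The paper is organized as follows. Section~\ref{sec:higher} contains the background on unitary cohomology, and Section~\ref{sec:twisted} that on twisted Brin--Thompson groups. We establish property (T) in Section~\ref{sec:T} and prove Theorem~\ref{thrm:vanish} in Section~\ref{sec:vanish}. Section~\ref{sec:examples} has the proof of Theorem~\ref{thrm:exist} and some consequences, and Section~\ref{sec:questions} has some questions.

\section{Higher property (T)}\label{sec:higher}

All groups are countable, and $E$ always denotes the Hilbert space of a unitary representation. We use \cite{brown} for group (co)homology and \cite{bhv} for property (T).

\begin{definition}[Property {$[\T_n]$}]
A group $G$ has \emph{property $[\T_n]$} if $\Ho^q(G;E)=0$ for all $1\le q\le n$ and all unitary representations $E$ of $G$. It has \emph{property $[\T_\infty]$} if it has $[\T_n]$ for all $n$.
\end{definition}

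For a subgroup $\Lambda\le G$, let $P(\Lambda)$ be the orthogonal projection onto the space $E^\Lambda$ of invariant vectors. If $\Lambda$ has property (T) and $A$ is a finite generating set, then $\sum_{a\in A}(1-a)^*(1-a)$ is invertible on $\ker P(\Lambda)$. Hence in this case
\begin{equation}\label{eq:coinv}
\operatorname{span}\{g\xi-\xi\mid g\in\Lambda,\ \xi\in E\}=\ker P(\Lambda),
\end{equation}
with no closure taken. So $P(\Lambda)$ identifies the coinvariants $\Ho_0(\Lambda;E)$ with $E^\Lambda$.

\subsection{Laplacians}

Let $G$ be of type $\F_\infty$, and fix a resolution of $\Z$ by free $\Z G$-modules of finite ranks $r_q$. Then $\Ho^*(G;E)$ is computed by a complex of Hilbert spaces $E^{r_q}$ whose differentials $d$ are matrices over $\Z G$. The adjoint complex computes $\Ho_*(G;E)$, and the evaluation pairing between cohomology and homology is induced by the inner product. Put $L_q=dd^*+d^*d\in M_{r_q}(C^*(G))$, where $C^*(G)$ is the full group $C^*$-algebra.

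For $c\in\Ho^q(G;E)$, let $\|c\|$ be the distance from a cocycle representing $c$ to the space of coboundaries. This is the norm of the projection of that cocycle to $\ker L_q$, so it is a Hilbertian seminorm. It is preserved by unitary equivalences of representations, and its square is additive over orthogonal direct sums of representations. Also, $\|c\|=0$ if and only if $c$ pairs to zero with all of $\Ho_q(G;E)$.

The next lemma is essentially in \cite{bn}.

\begin{lemma}\label{lem:laplace}
Let $G$ be of type $\F_\infty$ and let $q\ge1$. Suppose that $\|c\|=0$ for every $E$ and every $c\in\Ho^q(G;E)$. Then $L_q$ is invertible, and $\Ho^q(G;E)=\Ho_q(G;E)=0$ for every $E$.
\end{lemma}

\begin{proof}
The hypothesis says that $L_q$ is injective on $E^{r_q}$ for every $E$. If the positive element $L_q$ were not invertible, some state would vanish on it, and $L_q$ would have a kernel in the GNS representation of that state. Every unital representation of $M_{r_q}(C^*(G))$ has the form $E^{r_q}$, so this is impossible. Thus every vector of $E^{r_q}$ can be written as $dd^*v+d^*dv$, and the two summands are orthogonal. For a cocycle the second summand is zero, and for a cycle the first is zero.
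\end{proof}

\subsection{Direct products}

\begin{lemma}\label{lem:products}
Let $n\ge1$. Let $\Lambda_1,\dots,\Lambda_N$ be groups of type $\F_\infty$ with property (T) and property $[\T_{n-1}]$, and let $E$ be a unitary representation of their direct product $\Pi$. Then:
\begin{enumerate}
\item $\Ho_q(\Pi;E)=0$ for $0<q<n$.
\item $\Ho_n(\Pi;E)$ is generated by the images of the $\Ho_n(\Lambda_i;E)$.
\item The restriction map $\Ho^n(\Pi;E)\to\bigoplus_i\Ho^n(\Lambda_i;E)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $N$. Write $\Pi=\Pi'\times\Lambda_N$ and $E'=E^{\Lambda_N}$. By Lemma~\ref{lem:laplace}, the homology and cohomology of $\Lambda_N$ with coefficients in $E$ vanish in degrees $0<q<n$. By \eqref{eq:coinv}, both are $E'$ in degree $0$. The Lyndon--Hochschild--Serre spectral sequences therefore give $\Ho_q(\Pi;E)\cong\Ho_q(\Pi';E')$ for $q<n$, and exact sequences
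\begin{gather*}
\Ho_n(\Lambda_N;E)\to\Ho_n(\Pi;E)\to\Ho_n(\Pi';E'),\\
\Ho^n(\Pi';E')\to\Ho^n(\Pi;E)\to\Ho^n(\Lambda_N;E).
\end{gather*}
Since $E'$ is a direct summand of $E$, the composite $\Ho_n(\Pi';E)\to\Ho_n(\Pi;E)\to\Ho_n(\Pi';E')$ is surjective, and the composite $\Ho^n(\Pi';E')\to\Ho^n(\Pi;E)\to\Ho^n(\Pi';E)$ is injective. All three claims now follow from the corresponding claims for $\Pi'$.
\end{proof}

\section{Twisted Brin--Thompson groups}\label{sec:twisted}

Let $\Can=\{0,1\}^\N$, let $S$ be a countably infinite set, and put $X=\Can^S$. Suppose $\psi$ assigns a finite binary word to each $s\in S$, and that its \emph{support} $\{s\mid\psi(s)\text{ is non-empty}\}$ is finite. Define $\beta_\psi\colon X\to X$ by $\beta_\psi(x)_s=\psi(s)x_s$. The image $B(\psi)$ of $\beta_\psi$ is called a \emph{brick}. A permutation $\gamma$ of $S$ acts on $X$ by $t_\gamma(x)_s=x_{\gamma^{-1}s}$.

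\begin{definition}[Twisted Brin--Thompson group]
Let $\Gamma$ be a group of permutations of $S$. The group $SV_\Gamma$ consists of the homeomorphisms $g$ of $X$ for which there are two finite partitions of $X$ into bricks $B(\psi_i)$ and $B(\varphi_i)$, and elements $\gamma_i\in\Gamma$, such that
\begin{equation}\label{eq:pieces}
g=\beta_{\varphi_i}\,t_{\gamma_i}\,\beta_{\psi_i}^{-1}\quad\text{on }B(\psi_i).
\end{equation}
\end{definition}

Note that \eqref{eq:pieces} keeps its form when the partition $\{B(\psi_i)\}$ is refined. For finite $\sigma\subseteq S$, write $\Gamma_\sigma$ for the pointwise stabilizer of $\sigma$.

\begin{definition}[Admissible]\label{def:admissible}
Call a faithful action of $\Gamma$ on $S$ \emph{admissible} if it is transitive on $k$-tuples of distinct points for every $k$, and $\Gamma_\sigma$ is of type $\F_\infty$ for every finite $\sigma\subseteq S$, including $\sigma=\emptyset$.
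\end{definition}

\begin{cit}\cite[Theorem~3.4 and Theorem~D]{bz}\label{cit:bz}
The group $SV_\Gamma$ is simple. If $\Gamma$ has finitely many orbits on $S^k$ for every $k$, and $\Gamma$ and the stabilizers of all finite subsets of $S$ are of type $\F_\infty$, then $SV_\Gamma$ is of type $\F_\infty$.
\end{cit}

From now until the end of Section~\ref{sec:vanish} the action is admissible and $G=SV_\Gamma$. By Citation~\ref{cit:bz}, $G$ is an infinite simple group of type $\F_\infty$.

\subsection{Subgroups that leave some coordinates alone}

Let $\sigma\subseteq S$ be finite. The action of $\Gamma_\sigma$ on $S\setminus\sigma$ is again admissible. We set
\[
G_\sigma=(S\setminus\sigma)V_{\Gamma_\sigma},
\]
and regard this as a subgroup of $G$, acting on the second factor of $X=\Can^\sigma\times\Can^{S\setminus\sigma}$. Thus $G_\emptyset=G$. Let $K_\sigma$ be the larger group of all $g\in G$ with $g(x)_s=x_s$ for all $x\in X$ and $s\in\sigma$.

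Suppose $w$ assigns a word of length $k$ to each point of $\sigma$. For $\Lambda\le G_\sigma$, let $\Lambda^w$ be the copy of $\Lambda$ that acts as $\Lambda$ on the brick $B(w)$ and trivially elsewhere. Put
\[
K_\sigma(k)=\prod_w G_\sigma^w ,
\]
the product being over all $2^{k|\sigma|}$ such $w$. We have $K_\sigma(k)\le K_\sigma(k+1)$, and $K_\sigma(k)\le K_\tau(k)$ whenever $\tau\subseteq\sigma$. Conjugation by $t_\gamma$ takes $G_\sigma$ to $G_{\gamma\sigma}$ and $K_\sigma(k)$ to $K_{\gamma\sigma}(k)$.

\begin{observation}\label{obs:union}
The group $K_\sigma$ is the increasing union of the groups $K_\sigma(k)$.
\end{observation}

\begin{proof}
Write $g\in K_\sigma$ as in \eqref{eq:pieces}, refined so that all the words $\psi_i(s)$ with $s\in\sigma$ have the same length $k$. The condition $g(x)_s=x_s$ on $B(\psi_i)$ forces $\gamma_is=s$ and $\varphi_i(s)=\psi_i(s)$. Hence $g$ acts on each $B(w)$ as an element of $G_\sigma$.
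\end{proof}

The following lemma lets us vacate any coordinates that are far enough out.

\begin{lemma}\label{lem:retwist}
Let $g\in G$. There is a finite set $F(g)\subseteq S$, and for each finite $\tau\subseteq S$ a finite set $F(g,\tau)\supseteq\tau$, with the following property. If $\tau'$ is finite and disjoint from $F(g,\tau)$, then $g=hh'$ with $h\in G_{\tau'}$ and $h'\in K_\tau$. If in addition $\tau$ is disjoint from $F(g)$, then we can take $h'\in G_\tau$.
\end{lemma}

\begin{proof}
Write $g$ as in \eqref{eq:pieces}. Let $F(g)$ be the union of the supports of the $\varphi_i$ and $\psi_i$, and put $F(g,\tau)=F(g)\cup\tau\cup\bigcup_i\gamma_i\tau$. By high transitivity there are $\delta_i\in\Gamma$ that agree with $\gamma_i$ on $\tau$ and fix $\tau'$ pointwise. Define $h$ to be $\beta_{\varphi_i}t_{\delta_i}\beta_{\psi_i}^{-1}$ on $B(\psi_i)$. Then $h\in G_{\tau'}$, and on $B(\psi_i)$ we have
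\[
h^{-1}g=\beta_{\psi_i}\,t_{\delta_i^{-1}\gamma_i}\,\beta_{\psi_i}^{-1},\qquad\delta_i^{-1}\gamma_i\in\Gamma_\tau .
\]
This element lies in $K_\tau$. It lies in $G_\tau$ if the supports of the $\psi_i$ miss $\tau$.
\end{proof}

\begin{lemma}\label{lem:square}
Let $E$ be a unitary representation of $G$.
\begin{enumerate}
\item If $\sigma,\tau\subseteq S$ are finite and disjoint, then $P(G_\tau)P(G_\sigma)=P(G)$.
\item If $\tau\subseteq\sigma$ are finite and $s\notin\sigma$, then $P(K_{\tau\cup\{s\}}(k))P(K_\sigma(k))=P(K_\tau(k))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $\tau\ne\emptyset$. Let $\xi\in E^{G_\sigma}$. Choose pairwise disjoint sets $\tau_1,\tau_2,\dots$ of size $|\tau|$ in $S\setminus\sigma$, and put $\eta_i=P(G_{\tau_i})\xi$. Some $\gamma\in\Gamma_\sigma$ takes $\tau$ to $\tau_i$, and $t_\gamma$ fixes $\xi$. So $\langle\eta_i,\xi\rangle=\|P(G_\tau)\xi\|^2$ for all $i$. Pass to a subsequence along which $\eta_i$ converges weakly, say to $\eta$.

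Let $g\in G$. For $i$ large, and $j$ large depending on $i$, Lemma~\ref{lem:retwist} gives $g\in G_{\tau_j}G_{\tau_i}$. Hence $\langle g\eta_i,\eta_j\rangle=\langle\eta_i,\eta_j\rangle$. Letting $j$ and then $i$ tend to infinity gives $\langle g\eta,\eta\rangle=\|\eta\|^2$, so $\eta$ is $G$-invariant. As $P(G)\eta_i=P(G)\xi$ for all $i$, we get $\eta=P(G)\xi$. Thus $\|P(G_\tau)\xi\|=\|P(G)\xi\|$, and (1) follows since $P(G)\le P(G_\tau)$.

(2) Let $w$ range over the assignments of words of length $k$ to the points of $\tau$. Applying (1) to the admissible action of $\Gamma_\tau$ on $S\setminus\tau$ gives $P(G_{\tau\cup\{s\}}^w)P(G_\sigma^w)=P(G_\tau^w)$. Projections belonging to different $w$ commute, so
\[
P\Big(\prod_wG_{\tau\cup\{s\}}^w\Big)\,P\Big(\prod_wG_\sigma^w\Big)=P(K_\tau(k)).
\]
Now multiply by $P(K_{\tau\cup\{s\}}(k))$ on the left and by $P(K_\sigma(k))$ on the right. The claim follows from the inclusions $\prod_wG_{\tau\cup\{s\}}^w\le K_{\tau\cup\{s\}}(k)\le K_\tau(k)$ and $\prod_wG_\sigma^w\le K_\sigma(k)\le K_\tau(k)$.
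\end{proof}

\subsection{Commuting copies}\label{sec:copies}

Fix $s\in S$ and put $\Lambda=G_{\{s\}}$. For a clopen set $U\subseteq\Can$, let $\iota_U\colon\Lambda\to G$ send $h$ to the map that acts as $h$ on $\{x\mid x_s\in U\}$ and as the identity elsewhere. If $U$ and $W$ are disjoint, then $\iota_U$ and $\iota_W$ have commuting images and $\iota_{U\cup W}(h)=\iota_U(h)\iota_W(h)$.

Call a tuple of clopen subsets of $\Can$ \emph{proper} if its entries are non-empty and pairwise disjoint, and their union is not $\Can$. Thompson's group $V$ is transitive on proper tuples of each length. Acting on the coordinate $s$, it is a subgroup of $G$, and $v\iota_U(h)v^{-1}=\iota_{vU}(h)$ for $v\in V$. This proves:

\begin{observation}\label{obs:conj}
If $(U_1,\dots,U_r)$ and $(W_1,\dots,W_r)$ are proper, then a single element of $G$ conjugates $\iota_{U_i}$ to $\iota_{W_i}$ for all $i$. \qed
\end{observation}

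\section{Property (T)}\label{sec:T}

We keep the notation of Subsection~\ref{sec:copies}. The only facts about $\Lambda$ that the next proposition uses are that it is finitely generated and perfect.

\begin{proposition}\label{prop:relative}
Let $(\xi_n)$ be unit vectors in a unitary representation $E$ of $G$, with $\|g\xi_n-\xi_n\|\to0$ for all $g\in G$. Then $\|\xi_n-P(\iota_W(\Lambda))\xi_n\|\to0$ for every clopen $\emptyset\ne W\subsetneq\Can$.
\end{proposition}

\begin{proof}
All limits are taken along an arbitrary non-principal ultrafilter. Fix a finite generating set $A$ of $\Lambda$, and for clopen $U$ put
\[
\Delta_U=\sum_{a\in A}(1-\iota_U(a))^*(1-\iota_U(a)).
\]
For a proper tuple $(U_1,\dots,U_r)$ the operators $\Delta_{U_i}$ commute. Given a Borel condition on their joint spectrum, with spectral projection $Q$, write $\Prob(\text{condition})=\lim\|Q\xi_n\|^2$. This is a finitely additive probability measure. By Observation~\ref{obs:conj} it does not depend on the proper tuple, and in particular it is invariant under permutations of the $r$ coordinates. We have to show that $p=\Prob(\Delta_W>0)$ is zero.

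Fix $m,M\ge2$ and a proper tuple $(U_1,\dots,U_m,W_1,\dots,W_M)$. Put
\[
U=U_1\cup\dots\cup U_m,\qquad D_i=\Delta_{U_i},\qquad D=\sum_{i=1}^mD_i,\qquad T=\max_j\Delta_{W_j}.
\]

\emph{Step 1: two consequences of symmetry.} The tuple $(U,W_1,\dots,W_M)$ is proper, and at most one of $M+1$ numbers exceeds all the others. So
\begin{equation}\label{eq:sym1}
\Prob(\Delta_U>T)\le\frac1{M+1}.
\end{equation}
Next let $Z=D+\sum_j\Delta_{W_j}$, and call one of its $m+M$ summands \emph{large} if it is positive and at least $Z/2M$. At most $2M$ summands are large at any point of the joint spectrum, so a given one is large with probability at most $2M/m$. If $D_1>0$ and $D\le MT$, then $0<Z\le2MT$, so some $\Delta_{W_j}$ is large. Hence
\begin{equation}\label{eq:sym2}
p\le\Prob(D>MT)+\frac{2M^2}m.
\end{equation}

\emph{Step 2: comparing $\Delta_U$ with $D$.} For $x\in\C\Lambda$ write $x_i=\iota_{U_i}(x)$. Expanding $\iota_U(a)=\prod_i(1+(a_i-1))$ gives
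\[
\Delta_U=D-\sum_{|J|\ge2}R_J,\qquad R_J=\sum_{a\in A}\sum_{\epsilon=\pm1}\prod_{j\in J}(a_j^\epsilon-1),
\]
where $J\subseteq\{1,\dots,m\}$. Put $D_J=\prod_{j\in J}D_j^{1/2}$. We have $\|(a_j^\epsilon-1)v\|\le\|D_j^{1/2}v\|$ for $v\in E$, and operators with different indices commute. Therefore
\begin{equation}\label{eq:R1}
\|R_Jv\|\le2|A|\,\|D_Jv\|.
\end{equation}
Let $\mathfrak a$ be the augmentation ideal of $\C\Lambda$. It is generated as a left ideal by the $a-1$ with $a\in A$, so each $x\in\mathfrak a$ satisfies $\|x_iv\|\le C_x\|D_i^{1/2}v\|$ for some constant $C_x$. Since $\Lambda$ is perfect, $\mathfrak a=\mathfrak a^2$, so each $a^\epsilon-1$ is a finite sum of terms $x^*y$ with $x,y\in\mathfrak a$. Substitute this for the factor of $R_J$ with index $i$, and move $x_i^*$ across the inner product. We get a constant $C$ such that
\begin{equation}\label{eq:R2}
|\langle R_Jv,v'\rangle|\le C\,\|D_Jv\|\,\|D_i^{1/2}v'\|\qquad\text{for all }i\in J\text{ and }v,v'\in E.
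\end{equation}

\emph{Step 3: a test vector.} Since $\langle D\xi_n,\xi_n\rangle\to0$, there are $\varepsilon_n\to0$ such that $\xi_n'=\one_{\{D\le\varepsilon_n\}}\xi_n$ satisfies $\|\xi_n-\xi_n'\|\to0$. The condition $D>MT$ forces $D>0$, so we can choose $\varepsilon_n'>0$ such that
\[
\eta_n=\one_{\{D>MT,\ \varepsilon_n'\le D\le\varepsilon_n\}}\xi_n\quad\text{satisfies}\quad\lim\|\eta_n\|^2=\Prob(D>MT).
\]
Put $\zeta_n=D^{-1}\eta_n$. We now drop the index $n$, and write $o(1)$ for quantities with limit zero when $m$ and $M$ are fixed. By construction,
\[
\|\eta\|^2=\langle D\zeta,\xi'\rangle,\qquad\|D\zeta\|\le1,\qquad\|T\zeta\|\le\frac1M,\qquad\|D_J\zeta\|\le\varepsilon^{(|J|-2)/2}\quad(|J|\ge2).
\]
Also $\|D_i^{1/2}\xi'\|\le\varepsilon^{1/2}$. By \eqref{eq:R2} we get $\langle R_J\zeta,\xi'\rangle=o(1)$ for all $|J|\ge2$, and so
\begin{equation}\label{eq:eta}
\|\eta\|^2=\langle\Delta_U\zeta,\xi'\rangle+o(1).
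\end{equation}

We claim that $\|\Delta_U\zeta\|$ has a bound independent of $m$ and $M$. By \eqref{eq:R1}, $\|R_J\zeta\|=o(1)$ when $|J|\ge3$. If $J\ne J'$ both have size $2$, choose $i\in J\setminus J'$. Then $D_i$ commutes with $R_{J'}$, so \eqref{eq:R2} and \eqref{eq:R1} give
\[
|\langle R_J\zeta,R_{J'}\zeta\rangle|\le C\,\|R_{J'}D_i^{1/2}\zeta\|\le2C|A|\,\|D_{J'\cup\{i\}}\zeta\|=o(1).
\]
Thus the vectors $R_J\zeta$ with $|J|=2$ are asymptotically orthogonal. Since $\sum_{i<j}D_iD_j\le D^2$,
\begin{equation}\label{eq:bound}
\|\Delta_U\zeta\|\le\|D\zeta\|+2|A|\Big(\sum_{i<j}\langle D_iD_j\zeta,\zeta\rangle\Big)^{1/2}+o(1)\le1+2|A|+o(1).
\end{equation}

\emph{Step 4: conclusion.} Let $Q=\one_{\{\Delta_U\le T\}}$. By functional calculus for the commuting pair $\Delta_U,T$, we have $\Delta_UQ=TB$ for some contraction $B$. Hence
\[
|\langle\Delta_U\zeta,Q\xi'\rangle|=|\langle T\zeta,B\xi'\rangle|\le\frac1M.
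\]
By \eqref{eq:sym1}, $\lim\|(1-Q)\xi'\|\le(M+1)^{-1/2}$. Combining these with \eqref{eq:eta} and \eqref{eq:bound} bounds $\Prob(D>MT)$, and then \eqref{eq:sym2} gives
\[
p\le\frac{2M^2}m+\frac1M+\frac{1+2|A|}{\sqrt{M+1}}.
\]
Let $m\to\infty$ and then $M\to\infty$ to get $p=0$.
\end{proof}

\begin{theorem}\label{thrm:T}
If the action of $\Gamma$ on $S$ is admissible, then $SV_\Gamma$ has property (T).
\end{theorem}

\begin{proof}
Let $(\xi_n)$ be as in Proposition~\ref{prop:relative}, and let $s\in S$. The group $G_{\{s\}}$ lies in the product of the two commuting subgroups $\iota_{0\Can}(\Lambda)$ and $\iota_{1\Can}(\Lambda)$. Their projections commute, so the proposition gives $\|\xi_n-P(G_{\{s\}})\xi_n\|\to0$. The same holds for any other $s'\in S$, and $P(G_{\{s\}})P(G_{\{s'\}})=P(G)$ by Lemma~\ref{lem:square}(1). Hence $\|\xi_n-P(G)\xi_n\|\to0$, and $E$ has a non-zero invariant vector.
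\end{proof}

In particular, all the groups $G_\sigma$ and $K_\sigma(k)$ have property (T).

\section{Vanishing in every degree}\label{sec:vanish}

We first show that the homology of $G$ in the lowest possible degree comes from the subgroups $\iota_U(\Lambda)$. Then we show that cohomology classes vanish on these subgroups.

\subsection{A complex of coordinates}

Let $\pi_s\colon X\to\Can$ be the projection to the coordinate $s$. For a tuple $u=(u_0,\dots,u_p)$ of distinct points of $S$, put $\pi_u=(\pi_{u_0},\dots,\pi_{u_p})$. We also write $u$ for the underlying set, and $u^{(i)}$ for the tuple with $u_i$ deleted. The group $G$ acts on tuples of maps $X\to\Can$ by $g\cdot f=f\circ g^{-1}$. We have $t_\gamma\cdot\pi_u=\pi_{\gamma u}$, so all the $\pi_u$ of length $p+1$ lie in one orbit, which we call $Y_p$. The stabilizer of $\pi_u$ is $K_u$. With face maps given by deleting an entry, $Y=(Y_p)_{p\ge0}$ is a semisimplicial $G$-set.

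\begin{lemma}\label{lem:acyclic}
The augmented chain complex $\Z Y_*\to\Z$ is exact.
\end{lemma}

\begin{proof}
Let $f=g\cdot\pi_u\in Y_p$. For all but finitely many $s\in S$, Lemma~\ref{lem:retwist} gives $g=hh'$ with $h\in G_{\{s\}}$ and $h'\in K_u$. Then $(\pi_s,f)=h\cdot(\pi_s,\pi_u)$ lies in $Y_{p+1}$. A cycle involves only finitely many simplices, so one $s$ works for all of them. The cycle is then the boundary of its cone with apex $\pi_s$.
\end{proof}

\begin{lemma}\label{lem:row}
For every unitary representation $E$ of $G$, the complex of coinvariants $C_p=(\Z Y_p\otimes E)_G$ is exact in all degrees $p\ge1$.
\end{lemma}

\begin{proof}
Write $[u;\xi]$ for the class of $\pi_u\otimes\xi$, and $P_u^k$ for $P(K_u(k))$. We have $[u;\xi]=[\gamma u;t_\gamma\xi]$ for $\gamma\in\Gamma$. For fixed $u$, the map $\xi\mapsto[u;\xi]$ identifies $C_p$ with $\Ho_0(K_u;E)$. So by Observation~\ref{obs:union} and \eqref{eq:coinv}, it is surjective with kernel $\bigcup_k\ker P_u^k$. In particular $[u;\xi]=[u;P_u^k\xi]$ for every $k$.

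Let $[u;\xi]$ be a cycle of degree $p\ge1$. Choose $s\notin u$, put $v=u^{(p)}$, and choose $\gamma_i\in\Gamma$ fixing $s$ with $\gamma_iu^{(i)}=v$. The cycle condition says that $[v;\sum_i(-1)^it_{\gamma_i}\xi]=0$. Since $P_v^kt_{\gamma_i}=t_{\gamma_i}P_{u^{(i)}}^k$, there is a $k$ such that
\begin{equation}\label{eq:cycle}
\sum_i(-1)^it_{\gamma_i}\xi_i=0,\qquad\text{where }\xi_i=P_{u^{(i)}}^k\xi.
\end{equation}
Replacing $\xi$ by $P_u^k\xi$ changes neither $[u;\xi]$ nor the $\xi_i$, so we may assume that $\xi=P_u^k\xi$. Now Lemma~\ref{lem:square}(2) says that $P^k_{(s,u^{(i)})}\xi=\xi_i$. Hence
\[
[(s,u^{(i)});\xi]=[(s,u^{(i)});\xi_i]=[(s,v);t_{\gamma_i}\xi_i].
\]
By \eqref{eq:cycle} the alternating sum of these classes is zero, and so
\[
\partial[(s,u);\xi]=[u;\xi]-\sum_i(-1)^i[(s,u^{(i)});\xi]=[u;\xi].\qedhere
\]
\end{proof}

Recall that $\Lambda=G_{\{s\}}$ for a fixed $s\in S$.

\begin{proposition}\label{prop:generate}
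Let $n\ge1$, and suppose that $G_\sigma$ has $[\T_{n-1}]$ for every non-empty finite $\sigma$. Then for every unitary representation $E$ of $G$, the group $\Ho_n(G;E)$ is generated by the images of the maps
\[
(\iota_U)_*\colon\Ho_n(\Lambda;\iota_U^*E)\to\Ho_n(G;E),\qquad\emptyset\ne U\subsetneq\Can\text{ clopen}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:acyclic} and Shapiro's lemma there is a first quadrant spectral sequence \cite[Chapter~VII]{brown} converging to $\Ho_{p+q}(G;E)$, whose $(p,q)$ term on the first page is $\Ho_q(K_u;E)$ with $|u|=p+1$. Homology commutes with increasing unions, so this term is the direct limit of the $\Ho_q(K_u(k);E)$. By Lemma~\ref{lem:products}(1) it vanishes for $0<q<n$. The row $q=0$ is the complex $C_*$, so by Lemma~\ref{lem:row} the $(n,0)$ term vanishes on the second page. Hence the edge map $\Ho_n(K_{\{s\}};E)\to\Ho_n(G;E)$ is surjective.

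Every class in $\Ho_n(K_{\{s\}};E)$ comes from some $K_{\{s\}}(k)$ with $k\ge1$. This group is the direct product of the $\iota_{w\Can}(\Lambda)$ over the words $w$ of length $k$, and Lemma~\ref{lem:products}(2) finishes the proof.
\end{proof}

\subsection{Three copies}

We fix one resolution for $\Lambda$ as in Section~\ref{sec:higher}, and use it for all seminorms below.

\begin{proposition}\label{prop:three}
Let $n\ge1$, and suppose that $\Lambda$ has $[\T_{n-1}]$. Then $\|\iota_U^*c\|=0$ for every unitary representation $E$ of $G$, every $c\in\Ho^n(G;E)$, and every clopen $\emptyset\ne U\subsetneq\Can$.
\end{proposition}

\begin{proof}
Inner automorphisms act trivially on $\Ho^n(G;E)$. So if $g$ conjugates $\iota_U$ to $\iota_W$, then $\iota_W^*c$ is obtained from $\iota_U^*c$ by applying the unitary $g$ to the coefficients. By Observation~\ref{obs:conj}, the number $N=\|\iota_U^*c\|^2$ is therefore independent of $U$.

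Choose a proper triple $(U_1,U_2,U_3)$. Put $\Lambda_i=\iota_{U_i}(\Lambda)$, $\Pi=\Lambda_1\times\Lambda_2\times\Lambda_3$ and $P_i=P(\Lambda_i)$, and let $c_i\in\Ho^n(\Lambda_i;E)$ be the restriction of $c$. For $j\ne i$, operators on $E$ that commute with $\Lambda_i$, such as the elements of $\Lambda_j$, act on $\Ho^n(\Lambda_i;E)$ through the coefficients. The group $\Lambda_j$ fixes $c_i$, because $c_i$ is restricted from $\Pi$. Hence $\Delta_{U_j}c_i=0$, in the notation of Section~\ref{sec:T}. By property (T) the operator $\Delta_{U_j}+P_j$ is invertible, and
\[
(\Delta_{U_j}+P_j)(1-P_j)c_i=\Delta_{U_j}c_i=0.
\]
So $c_i=P_jc_i$ for both $j\ne i$. In other words $c_i$ has coefficients in the summand $E_i\oplus E_0$, where
\[
E_i=(1-P_i)\prod_{j\ne i}P_j\,E,\qquad E_0=P_1P_2P_3E.
\]
Write $c_i=a_i+b_i$ accordingly. The spaces $E_0,E_1,E_2,E_3$ are $\Pi$-invariant and mutually orthogonal.

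The action of $\Pi$ on $E_i\oplus E_0$ factors through $\Lambda_i$, so we can inflate $c_i$ to a class $\tilde c_i\in\Ho^n(\Pi;E)$. It restricts to $c_i$ on $\Lambda_i$ and to zero on the other two factors. By Lemma~\ref{lem:products}(3), the restriction of $c$ to $\Pi$ is $\tilde c_1+\tilde c_2+\tilde c_3$.

For $\emptyset\ne I\subseteq\{1,2,3\}$ put $U_I=\bigcup_{i\in I}U_i$. The map $\iota_{U_I}$ is the diagonal embedding of $\Lambda$ in the factors indexed by $I$. Identifying each $\Lambda_i$ with $\Lambda$, we get $\iota_{U_I}^*c=\sum_{i\in I}(a_i+b_i)$. Thus
\[
N=q(I),\qquad\text{where}\quad q(I)=\sum_{i\in I}\|a_i\|^2+\Big\|\sum_{i\in I}b_i\Big\|^2 .
\]
Expanding the squares shows that
\[
q(\{1,2,3\})-\sum_{|I|=2}q(I)+\sum_{|I|=1}q(I)=0.
\]
The left side is $N-3N+3N$, so $N=0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thrm:vanish}
If the action of $\Gamma$ on $S$ is admissible, then $SV_\Gamma$ has property $[\T_\infty]$.
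\end{theorem}

\begin{proof}
We prove $[\T_n]$ by induction on $n$, for all admissible actions at once. Property $[\T_0]$ is vacuous. Let $n\ge1$. By the inductive hypothesis every $G_\sigma$ has $[\T_{n-1}]$, so Propositions~\ref{prop:generate} and~\ref{prop:three} apply. Let $c\in\Ho^n(G;E)$. For clopen $\emptyset\ne U\subsetneq\Can$ and $z\in\Ho_n(\Lambda;\iota_U^*E)$, Proposition~\ref{prop:three} gives
\[
\langle c,(\iota_U)_*z\rangle=\langle\iota_U^*c,z\rangle=0.
\]
By Proposition~\ref{prop:generate}, $c$ pairs to zero with all of $\Ho_n(G;E)$, that is, $\|c\|=0$. Since $E$ and $c$ were arbitrary, Lemma~\ref{lem:laplace} shows that $\Ho^n(G;E)=0$ for every $E$.
\end{proof}

\section{Examples and consequences}\label{sec:examples}

It remains to exhibit an admissible action.

\begin{example}[Thompson's group $V$]\label{ex:V}
Let $S\subseteq\Can$ be the set of sequences that are eventually $0$, and let $\Gamma=V$. The action is faithful since $S$ is dense. Any $r$ distinct points of $S$ can be written as $w_10^\infty,\dots,w_r0^\infty$ with $(w_1\Can,\dots,w_r\Can)$ proper. Given a second such list, an element of $V$ performs the prefix replacements $w_ix\mapsto w_i'x$, so the action is highly transitive.

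The group $V$ is of type $\F_\infty$ \cite{brown87}. So are the stabilizers $\Gamma_\sigma$, by work of Belk--Hyde--Matucci \cite{bhm}, and we recall the argument. Write $\sigma$ as above, and let $N_j\le\Gamma_\sigma$ be the subgroup fixing $w_1\Can,\dots,w_j\Can$ pointwise. Then $N_r\cong V$ and $N_0=\Gamma_\sigma$. Choose $t_j\in N_{j-1}$ with $t_j(w_jx)=w_j0x$. The germ at $w_j0^\infty$ defines a homomorphism $N_{j-1}\to\Z$ sending $t_j$ to a generator, and its kernel is the increasing union of the $t_j^kN_jt_j^{-k}$. So $N_{j-1}$ is an ascending HNN extension of $N_j$. By downward induction, every $N_j$ is of type $\F_\infty$. Hence the action is admissible.
\end{example}

\begin{theorem}\label{thrm:exist}
There is an infinite simple group of type $\F_\infty$ with property $[\T_\infty]$.
\end{theorem}

\begin{proof}
Apply Citation~\ref{cit:bz} and Theorem~\ref{thrm:vanish} to Example~\ref{ex:V}.
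\end{proof}

\begin{remark}\label{rmk:sharp}
No infinite group with a finite classifying space has $[\T_\infty]$. For such a group, trivial coefficients would give Euler characteristic $1$. The regular representation has no invariant vectors, so all the $\ell^2$-Betti numbers would vanish, giving Euler characteristic $0$.
\end{remark}

Let us record two consequences. The first extends the vanishing to all modules over the full group $C^*$-algebra.

\begin{corollary}
Let $G=SV_\Gamma$ for an admissible action. Then $\Ho^n(G;\mathcal M)=0$ for every $n\ge1$ and every unital left $C^*(G)$-module $\mathcal M$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:laplace}, $L_n$ and $L_{n+1}$ are invertible over $C^*(G)$. Since $dL_n=L_{n+1}d$, if $f$ is an $n$-cocycle then so is $L_n^{-1}f$. Hence $f=dd^*L_n^{-1}f$ is a coboundary.
\end{proof}

For the second, let $\|\cdot\|_{\mathrm{Fr}}$ be the unnormalized Hilbert--Schmidt norm on matrices.

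\begin{corollary}
Let $G=SV_\Gamma$ for an admissible action. Let $\phi_k\colon G\to U(d_k)$ be maps with $\|\phi_k(gh)-\phi_k(g)\phi_k(h)\|_{\mathrm{Fr}}\to0$ for all $g,h\in G$. Then $\|\phi_k(g)-1\|_{\mathrm{Fr}}\to0$ for all $g\in G$.
\end{corollary}

\begin{proof}
By \cite[Theorem~1.2]{dglt}, for a finitely presented group whose second cohomology vanishes in every unitary representation, such a sequence is pointwise asymptotic in $\|\cdot\|_{\mathrm{Fr}}$ to a sequence of homomorphisms. Finitely generated linear groups are residually finite, so the infinite simple group $G$ has no non-trivial homomorphism to any $U(d)$.
\end{proof}

\section{Questions}\label{sec:questions}

We end with some questions that our methods leave open.

\begin{question}[Finitely many coordinates?]
Do the Brin--Thompson groups $nV$ have $[\T_\infty]$ for $n\ge2$? Lemmas~\ref{lem:square} and~\ref{lem:acyclic} both need an unlimited supply of unused coordinates, so a different argument would be required.
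\end{question}

\begin{question}[Other coefficients?]
Does Theorem~\ref{thrm:vanish} hold for isometric representations on uniformly convex Banach spaces? The spectral theorem is essential to our proof of Proposition~\ref{prop:relative}.
\end{question}

\begin{question}[Torsion-free examples?]
Is there an infinite torsion-free group of type $\F_\infty$ with $[\T_\infty]$? Our examples contain $V$, and hence every finite group.
\end{question}

\end{document}
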